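\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,mathtools}
\usepackage{natbib}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{lemma}{Lemma}[section]
\newenvironment{proof}[1][Proof]{\par\medskip\noindent\textbf{#1.} }{\hfill \rule{0.5em}{0.5em}\par\medskip}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ball}{\overline{B}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Capa}{Cap}

\begin{document}

\title{Local depth and the sharp asymptotics of the constant in Pach's selection theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
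\maketitle

\begin{abstract}
Pach's selection theorem states that any $d+1$ finite sets in $\R^d$ have subsets, each of relative size at least $c_d$, such that all simplices with one vertex in each subset share a point. Earlier estimates placed $\log(1/c_d)$ between the orders $d\log d$ and $d^2\log d$. In this paper, we close the gap and prove that the optimal constant is $c_d=((e+o(1))/(2\pi d))^{d/2}$. First, we attach a local depth to every linear frame and compute its integral over all frames. This reduces selection to a lower bound on a random determinant. Second, we show that, under extreme localization, the reduction can be carried out inside small balls at a subexponential cost. Third, using mixed discriminants, we identify balls for which the determinant is as large as their masses require. Finally, we prove a matching upper bound for the normal distribution, through an inequality for the solid angles of a simplex.
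\end{abstract}

\section{Introduction}

The simplicial depth of a point is the probability that a random simplex contains it. It was introduced in statistics by \citet{Liu-1990}, and the existence of points of large depth had been established earlier by \citet{Barany-1982} and \citet{Boros-1984}. A stronger requirement is that the point lie in \emph{every} simplex whose vertices are taken from prescribed regions of substantial probability. \citet{Pach-1998}, extending a planar result of \citet{Barany-1990}, proved that such regions always exist, even when each vertex has its own distribution. The present paper determines how large they can be taken in high dimensions.

To state the problem, let $n=d+1$ and let $\triangle[y_1,\dots,y_n]$ be the convex hull of $y_1,\dots,y_n\in\R^d$. Nonempty closed sets $F_1,\dots,F_n\subset\R^d$ \emph{surround} a point $x$ if $x\in\triangle[y_1,\dots,y_n]$ for all $y_1\in F_1,\dots,y_n\in F_n$. For Borel probability measures $P_1,\dots,P_n$ on $\R^d$, let
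\begin{equation*}
\sigma(P_1,\dots,P_n)\coloneqq\sup\Big\{\min_{i}P_i(F_i)\,:\,F_1,\dots,F_n\text{ surround some point}\Big\},
\end{equation*}
and let $c_d$ be the infimum of $\sigma$ over all such measures. The infimum is unchanged if the $P_i$ are uniform on finite sets of equal size (see Lemma \ref{lemma_usc}). Thus $c_d$ is the optimal constant in Pach's theorem.

The original proof gives a lower bound that is triply exponentially small in $d$. \citet{Karasev-2015} obtained a doubly exponential one and, by relating the problem to solid angles of simplices, a superexponentially small upper bound. \citet{Fox-2016} improved the lower bound with a density theorem for semialgebraic hypergraphs. The resulting estimates, which are the best that we know of, are
\begin{equation*}
2^{-O(d^2\log d)}\le c_d\le e^{-(1/2-o(1))\,d\log d}.
\end{equation*}
The two exponents differ by a factor of order $d$. Our main result is
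\begin{equation}\label{main}
c_d=\left(\frac{e+o(1)}{2\pi d}\right)^{d/2}\qquad\text{as }d\to\infty.
\end{equation}
It identifies both the term of order $d\log d$ and the term of order $d$ in $\log(1/c_d)$. We also give explicit bounds of the form $(C\sqrt d)^{-d}$, on both sides, in every dimension.

The idea of localizing comes from the theory of local depth, which was proposed by \citet{Agostinelli-2011} and developed in several dimensions by \citet{Francisci-2020}. The latter authors count only small simplices around a point. Their local sets are translates and dilates of a single set. Hence, after a change of variables, local depth divided by volume approximates a product of densities, and it converges to that product under extreme localization. Our construction is analogous, with linear maps in place of translations. The local set is now attached to a frame, that is, a basis of $\R^n$, and it is a product of $n$ sets that surround a point by construction. Its probability, divided by its volume, is again a product of approximate densities. Integrating over all frames shows that, for some frame, none of the $n$ factors is small.

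The bound so obtained is proportional to the expected absolute determinant of $n$ independent vectors. In a suitable linear position, a theorem of \citet{Gurvits-2006} shows that this expectation is at least $e^{-n}$, which already gives the right order of $c_d^{1/d}$. The constant in \eqref{main} needs more. A symmetrization inequality going back to \citet{Macbeath-1951} says that distributions that are spread out admit large determinants. However, it applies only to smoothed versions of the distributions, and the smoothing may create directions in which the original distributions have no mass. Most of the technical work consists in removing the smoothing at a small cost.

The paper is arranged as follows. Subsection \ref{subsection_analytic} introduces the local depth of a frame, and Subsection \ref{subsection_extreme} treats extreme localization. Subsection \ref{subsection_background} collects background material, Subsection \ref{subsection_balls} contains the determinant estimates, and Subsection \ref{subsection_lower} gives the lower bounds. The upper bound is in Section \ref{section_normal}, and Section \ref{section_concluding} lists some remaining questions. All proofs are in the appendix.

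As for notation, $Y$ is the matrix with columns $y_1,\dots,y_n$, and similarly for $U$, $T$ and $Z$. The standard basis of $\R^n$ is $e_1,\dots,e_n$, and $\mathbf 1=\sum_ie_i$. The closed Euclidean ball with center $z$ and radius $r$ is $\Ball_r(z)$, and $\kappa_n$ is the volume of the unit ball in $\R^n$. The eigenvalues of a symmetric matrix $A$ are $\lambda_1(A)\ge\dots\ge\lambda_n(A)$, and $A\preceq B$ means that $B-A$ is positive semidefinite (p.s.d.).

\section{Local depth of frames and extreme localization}

\subsection{Analytic properties}\label{subsection_analytic}

A \emph{frame} is an invertible $n\times n$ matrix $U$. A \emph{window} is a compact set
\begin{equation*}
\Theta\subset\Big\{t\in[0,\infty)^n\,:\,\sum_jt_j<1\Big\}\quad\text{with}\quad v\coloneqq\vol(\Theta)>0 .
\end{equation*}
It plays the role of the localizing parameter. We identify $\Theta^n$ with the set of matrices whose columns lie in $\Theta$.

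\begin{definition}
For a frame $U$, let $W_i(U)\coloneqq\{U(e_i-t):t\in\Theta\}$. The local set of $U$ is
\begin{equation*}
Z_\Theta(U)\coloneqq W_1(U)\times\dots\times W_n(U)=\{U(I-T):T\in\Theta^n\}.
\end{equation*}
Given locally finite Borel measures $\nu_1,\dots,\nu_n$ on $\R^n$, the local depth of $U$ is the product measure of $Z_\Theta(U)$, and the $\Theta$-approximations are
\begin{equation*}
f_i(U)\coloneqq\frac{\nu_i(W_i(U))}{\vol(W_i(U))}=\frac{\nu_i(W_i(U))}{v\,\abs{\det U}}.
\end{equation*}
\end{definition}

Thus $\prod_if_i(U)$ is the local depth divided by the volume of the local set. If $\nu_i$ is the Lebesgue measure, then $f_i\equiv1$. The shape of the window is explained by the following lemma.

\begin{lemma}\label{lemma_cone}
For $T\in\Theta^n$, we have $0<\det(I-T)\le1$, and $(I-T)^{-1}-I$ has nonnegative entries. In particular, for every $Y\in Z_\Theta(U)$, the vector $U\mathbf 1$ is a linear combination of $y_1,\dots,y_n$ with positive coefficients.
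\end{lemma}

The invariance $Z_\Theta(U)=U\,Z_\Theta(I)$ leads to an exact change of variables. Below, $E_T$ denotes expectation with $T$ uniform on $\Theta^n$, and $dU$ is the Lebesgue measure on matrices.

\begin{proposition}\label{proposition_change}
For every measurable function $g\ge0$ on frames,
\begin{equation*}
\int g(U)\prod_{i=1}^nf_i(U)\,dU=\int_{\det Y\ne0}E_T\left[\frac{g(Y(I-T)^{-1})}{\det(I-T)^{n}}\right]d\nu_1(y_1)\cdots d\nu_n(y_n).
\end{equation*}
\end{proposition}

We apply this identity once to the given measures, and once more for each $i$ with $\nu_i$ replaced by the Lebesgue measure. Comparing the results produces a frame at which all $n$ sets have large measure.

\begin{theorem}\label{theorem_window}
Let $\nu_i$ be probability measures with compact supports $K_i\subset\R^n$. Suppose that $a\coloneqq E\abs{\det Y}>0$, where the columns $y_i\sim\nu_i$ are independent. Let $V_1,\dots,V_n\in(0,\infty)$ be such that, for each $i$, each $T\in\Theta^n$ and each choice of $y_j\in K_j$ for $j\ne i$,
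\begin{equation}\label{volume_condition}
\vol\big\{y_i\in\R^n\,:\,\det Y\ne0,\ W_i(Y(I-T)^{-1})\cap K_i\ne\emptyset\big\}\le V_i .
\end{equation}
Then there is a frame $U$ such that $\nu_i(W_i(U))\ge va/(2nV_i)$ for all $i$.
\end{theorem}

\subsection{Extreme localization}\label{subsection_extreme}

No window has volume greater than $1/n!$. In high dimensions, one can come close to this volume while all coordinates of $t$ tend to zero. Specifically, let $k_n\coloneqq n^{1/10}$ and
\begin{equation*}
\Theta_n\coloneqq\Big\{t\in[0,k_n/n]^n\,:\,\sum_jt_j\le1-1/k_n\Big\}.
\end{equation*}
For this window, the set in \eqref{volume_condition} is hardly larger than a ball containing $K_i$.

\begin{theorem}\label{theorem_extreme}
Fix $L\ge1$. Let $\nu_i$ and $a>0$ be as in Theorem \ref{theorem_window}. Suppose that $K_i$ is contained in $\Ball_L(0)$ and also in some ball of radius $R_i\ge1/L$. Then, for the window $\Theta_n$ and all large $n$, there is a frame $U$ such that
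\begin{equation*}
\nu_i(W_i(U))\ge e^{-o(n)}\frac{a}{n!\,\kappa_nR_i^n},\qquad i=1,\dots,n .
\end{equation*}
The term $o(n)$ and the threshold for $n$ depend only on $L$.
\end{theorem}

\begin{remark}\label{remark_stirling}
By Stirling's formula, $1/(n!\,\kappa_n)=(e/(2\pi n))^{n/2}e^{o(n)}$. This is the source of the constant in \eqref{main}.
\end{remark}

\section{Selection}

\subsection{Mathematical background}\label{subsection_background}

The first lemma allows us to work with any convenient dense class of distributions.

\begin{lemma}\label{lemma_usc}
If $P_i^k\to P_i$ weakly for every $i$, then
\begin{equation*}
\sigma(P_1,\dots,P_n)\ge\limsup_{k\to\infty}\sigma(P_1^k,\dots,P_n^k).
\end{equation*}
Hence $c_d$ is the infimum of $\sigma$ over any weakly dense family of $n$-tuples.
\end{lemma}

We call probability measures $\mu_1,\dots,\mu_n$ on the unit sphere of $\R^n$ \emph{jointly isotropic} if $\sum_i\int yy^\top d\mu_i(y)=I$. Part (i) of the next lemma is a well-known normalization \citep{Tyler-1987,Barthe-1998,Forster-2002}. For $y\in\R^d$, write $\hat y=(y,1)\in\R^n$.

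\begin{lemma}\label{lemma_position}
Let $P_1,\dots,P_n$ have bounded densities with compact support.\\
(i) There is an invertible matrix $A$ such that the images $\mu_i$ of $P_i$ under $\varphi(y)\coloneqq A\hat y/\norm{A\hat y}$ are jointly isotropic.\\
(ii) For any window, frame $U$ and numbers $w_i>0$, the sets $F_i=\{y\in\R^d:w_i\varphi(y)\in W_i(U)\}$ surround a point, provided that they are nonempty.
\end{lemma}

For a tuple $M=(M_1,\dots,M_n)$ of p.s.d.\ $n\times n$ matrices, the \emph{mixed discriminant} $D(M)$ is the coefficient of $x_1\cdots x_n$ in $\det(\sum_ix_iM_i)$. The \emph{capacity} is
\begin{equation*}
\Capa(M)\coloneqq\inf_{x_1,\dots,x_n>0}\frac{\det(\sum_ix_iM_i)}{x_1\cdots x_n}.
\end{equation*}
Sums and multiples of tuples are taken entrywise. The function $D$ is multilinear, and $D(y_1y_1^\top,\dots,y_ny_n^\top)=(\det Y)^2$. Therefore $D$ is nonnegative and nondecreasing in each p.s.d.\ argument. Moreover, for independent bounded columns,
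\begin{equation}\label{second_moment}
E(\det Y)^2=D(Ey_1y_1^\top,\dots,Ey_ny_n^\top).
\end{equation}

A real polynomial is \emph{stable} if it has no zero with all coordinates in the open upper half-plane. We use two standard facts \citep{Wagner-2011}. First, $\det(\sum_ix_iM_i)$ is stable or identically zero, for any number of p.s.d.\ matrices $M_i$. Second, the property of being stable or zero is preserved by differentiating in a nonnegative direction and by giving a real value to a variable. We also need the following published results.

\begin{proposition}\label{proposition_known}
(i) \textup{\citep{Gurvits-2006}} If the $M_i$ are p.s.d., $\tr M_i=1$ and $\sum_iM_i=I$, then $D(M)\ge n!/n^n$.\\
(ii) \textup{\citep{Gurvits-Leake-2021}} Let $p$ be a stable homogeneous polynomial of degree $n$ in $n$ variables, with nonnegative coefficients and $p(\mathbf 1)=1$. If $s\coloneqq\frac12\norm{\nabla p(\mathbf 1)-\mathbf 1}_1<1$, then $p(x)\ge(1-s)^nx_1\cdots x_n$ for all positive $x$.\\
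(iii) \textup{\citep{Fiedler-1971}} If $A$ and $B$ are p.s.d., then $\det(A+B)\ge\prod_j(\lambda_j(A)+\lambda_j(B))$.
\end{proposition}

\subsection{Identification of balls with large determinant}\label{subsection_balls}

We intend to apply Theorem \ref{theorem_extreme} to the measures $\mu_i$ conditioned on small balls. If the $\mu_i$ are spread out, these balls have little mass, and the loss must be recovered from the determinant. This is possible because of the following version, for several sets, of the inequality of \citet{Macbeath-1951}.

\begin{lemma}\label{lemma_macbeath}
If $E_1,\dots,E_n\subset\R^n$ are bounded Borel sets with $\vol(E_i)\ge\kappa_n\rho_i^n$ and $\rho_i>0$, then $\sup\{\abs{\det Z}:z_i\in E_i\}\ge\rho_1\cdots\rho_n$.
\end{lemma}

Lemma \ref{lemma_macbeath} concerns the centers of the balls. The determinant of random points in the balls may still vanish, and the next two lemmas repair this. The first refines the induction of \citet{Gurvits-2008}. It shows that capacity and mixed discriminant are close when the matrices are nearly of rank one. Related inequalities appear in \citet{Anari-2017}, and capacity was used to choose one vector from each of several sets by \citet{Nikolov-2016}.

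\begin{lemma}\label{lemma_rounding}
Let $N$ and $M$ be tuples of p.s.d.\ matrices, with each $N_i$ of rank at most one. Then, for $0<\theta\le1$,
\begin{equation*}
\Capa(N+\theta^2M)\le e^{\theta n}D(N+\theta M).
\end{equation*}
In particular, $D(M)\ge e^{-n}\Capa(M)$.
\end{lemma}

The second lemma bounds a capacity from below by a regularized determinant, which is insensitive to small displacements of the columns.

\begin{lemma}\label{lemma_completion}
Let $1\le m\le n/2$ be an integer and let $h,\theta\in(0,1]$. Let $N_i=y_iy_i^\top$ with $\norm{y_i}\le1$, and let $M$ and $S$ be tuples of p.s.d.\ matrices such that\\
(i) $\sum_iM_i\preceq I$ and $\Capa(M)\ge1/2$;\\
(ii) $\lambda_{n-m}(\sum_{i\in J}S_i)\ge h$ for every set $J$ of $m$ indices.\\
Then
\begin{equation*}
\Capa\big(N+\theta^2(M+S)\big)\ge\frac1{4(n+1)}\left(\frac{\theta^4m^2}{4en^2}\right)^{m}\det(Y^\top Y+\theta^2hI).
\end{equation*}
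\end{lemma}

Note that $h$ enters only through the regularization, so it may be very small. Combining the three lemmas, we obtain the balls that we need.

\begin{theorem}\label{theorem_balls}
There is an absolute constant $C$ with the following property. For every $\epsilon\in(0,1/4)$ there are $r\in(0,1)$ and $n_0$ such that, if $n\ge n_0$ and $\mu_1,\dots,\mu_n$ are jointly isotropic, then there are $z_i\in\R^n$ and $\rho_i\in[r/2,2]$ with
\begin{equation}\label{ball_mass}
\mu_i(\Ball_r(z_i))\ge\frac{1}{2n^5}\left(\frac r{\rho_i}\right)^n,\qquad i=1,\dots,n,
\end{equation}
and
\begin{equation}\label{ball_determinant}
E\abs{\det Y}\ge e^{-Cn\epsilon\log(1/\epsilon)}\rho_1\cdots\rho_n .
\end{equation}
Here the columns are independent, and $y_i$ has distribution $\mu_i$ conditioned on $\Ball_r(z_i)$.
\end{theorem}

\subsection{Lower bounds}\label{subsection_lower}

Theorem \ref{theorem_window}, applied directly to jointly isotropic measures, gives part (i) of the next theorem. For part (ii), we divide the $i$-th ball of Theorem \ref{theorem_balls} by $\rho_i$ and apply Theorem \ref{theorem_extreme}. The numbers $r$ and $\rho_i$ then cancel.

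\begin{theorem}\label{theorem_lower}
(i) For every $d\ge1$, $c_d\ge(50\sqrt{d+1})^{-(d+1)}$.\\
(ii) $\liminf_{d\to\infty}d\,c_d^{2/d}\ge e/(2\pi)$.
\end{theorem}

\section{The normal example}\label{section_normal}

Let $\gamma$ be the standard normal distribution on $\R^d$. For affinely independent $v_1,\dots,v_n\in\R^d$, the \emph{vertex cones} are
\begin{equation*}
C_i\coloneqq\Big\{\sum_{j\ne i}s_j(v_j-v_i)\,:\,s_j\ge0\Big\}.
\end{equation*}
Thus $\gamma(C_i)$ is the normalized solid angle of the simplex at $v_i$. The reduction of the upper bound to such cones is due to \citet{Karasev-2015}. We prove it in the form that we use.

\begin{lemma}\label{lemma_corner}
If $F_1,\dots,F_n$ have positive Lebesgue measure and surround $x$, then there is a simplex whose vertex cones satisfy $F_i\subset x+C_i$ for all $i$.
\end{lemma}

\begin{theorem}\label{theorem_upper}
For every simplex and every $x\in\R^d$,
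\begin{equation*}
\Big(\prod_{i=1}^n\gamma(x+C_i)\Big)^{1/n}\le\sqrt n\left(\frac e{2\pi n}\right)^{d/2}.
\end{equation*}
\end{theorem}

By Lemma \ref{lemma_corner}, the right-hand side bounds $\sigma(\gamma,\dots,\gamma)$. Together with Theorem \ref{theorem_lower}, this proves the main result.

\begin{corollary}\label{corollary_main}
For every $d\ge1$,
\begin{equation*}
(50\sqrt{d+1})^{-(d+1)}\le c_d\le\sqrt{d+1}\left(\frac e{2\pi(d+1)}\right)^{d/2},
\end{equation*}
and $\lim_{d\to\infty}d\,c_d^{2/d}=e/(2\pi)$.
\end{corollary}

\begin{remark}
The example uses $n$ copies of one distribution. Hence Corollary \ref{corollary_main} also holds if the infimum defining $c_d$ is restricted to $P_1=\dots=P_n$.
\end{remark}

\begin{remark}
For $x=0$, Theorem \ref{theorem_upper} bounds the smallest solid angle of any simplex. For $d=2$ and $d=3$ the bound is about $0.250$ and $0.071$, while the regular simplex has angles $1/6$ and about $0.044$. In general, the angle of the regular simplex is asymptotic to $\sqrt{n/2}\;e^{-1}(e/(2\pi d))^{d/2}$ \citep{Rogers-1961}. The bound is therefore sharp up to a factor $\sqrt{2e}+o(1)$.
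\end{remark}

\section{Concluding remarks}\label{section_concluding}

We have determined the optimal constant in Pach's selection theorem up to a factor $e^{o(d)}$. At this precision, the hardest case is that of $d+1$ identical normal distributions. The lower bound comes from averaging a local depth over linear frames, and it uses neither a regularity lemma nor a prior bound on simplicial depth.

Several questions remain. Our results do not give the value of $c_d$ for a fixed $d\ge2$, and the proof of Theorem \ref{theorem_lower} (ii) yields only slow convergence. It would be interesting to know whether the upper bound in Corollary \ref{corollary_main} is sharp up to a polynomial factor. Finally, the argument proves that a good frame exists but does not provide an efficient way to find one.

\appendix

\section{Proofs}

\begin{proof}[Proof of Lemma \ref{lemma_cone}]
The matrix $T$ is nonnegative, with column sums less than one. Hence $(I-T)^{-1}=\sum_{k\ge0}T^k$ and $\det(I-T)=\exp(-\sum_{k\ge1}\tr(T^k)/k)\in(0,1]$. If $Y=U(I-T)$, then $U\mathbf 1=Y(I-T)^{-1}\mathbf 1$, and all entries of $(I-T)^{-1}\mathbf 1$ are at least one.
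\end{proof}

\begin{proof}[Proof of Proposition \ref{proposition_change}]
By Tonelli's theorem, the left-hand side is the integral, with respect to $\nu_1\otimes\dots\otimes\nu_n$, of
\begin{equation*}
v^{-n}\int g(U)\,\mathbf I(I-U^{-1}Y\in\Theta^n)\,\frac{dU}{\abs{\det U}^n}.
\end{equation*}
For singular $Y$ this vanishes, by Lemma \ref{lemma_cone}. The measure $dU/\abs{\det U}^n$ is a Haar measure on the group of frames, invariant under multiplication on either side and under inversion. For invertible $Y$, the substitution $Q=U^{-1}Y$ therefore gives
\begin{equation*}
v^{-n}\int g(YQ^{-1})\,\mathbf I(I-Q\in\Theta^n)\,\frac{dQ}{\abs{\det Q}^n}.
\end{equation*}
It remains to put $T=I-Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem_window}]
Let $\delta_i=va/(2nV_i)$ and $\Lambda_k=E_T\det(I-T)^{-k}$. By Lemma \ref{lemma_cone} and compactness, $0<\Lambda_n\le\Lambda_{n+1}<\infty$. Suppose that every frame $U$ has an index $i$ with $\nu_i(W_i(U))<\delta_i$. For that index, $\abs{\det U}f_i(U)\le\delta_i/v$, and $f_i(U)=0$ unless $W_i(U)$ meets $K_i$. Hence, for all $U$,
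\begin{equation*}
\abs{\det U}\prod_jf_j(U)\le\sum_i\frac{\delta_i}v\,\mathbf I(W_i(U)\cap K_i\ne\emptyset)\prod_{j\ne i}f_j(U).
\end{equation*}
By Proposition \ref{proposition_change}, the left-hand side has integral $a\Lambda_{n+1}$. To the $i$-th term on the right we apply the same proposition with $\nu_i$ replaced by the Lebesgue measure. Integrating first in $y_i$ and using \eqref{volume_condition}, we see that this term has integral at most $\delta_iV_i\Lambda_n/v=a\Lambda_n/(2n)$. Thus $\Lambda_{n+1}\le\Lambda_n/2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem_extreme}]
Write $k=k_n$. A given coordinate of a uniform point of the simplex $\{t\ge0:\sum_jt_j\le1-1/k\}$ exceeds $k/n$ with probability at most $(1-k/n)^n\le e^{-k}$. Hence
\begin{equation*}
v\ge(1-ne^{-k})(1-1/k)^n/n!=e^{-o(n)}/n! .
\end{equation*}
By Theorem \ref{theorem_window}, it suffices to verify \eqref{volume_condition} with $V_i=e^{o(n)}\kappa_nR_i^n$.

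Fix $i$, $T$ and $y_j\in K_j$ for $j\ne i$. Let $y_i$ belong to the set in \eqref{volume_condition}, and put $U=Y(I-T)^{-1}$. There is $t'\in\Theta_n$ such that $y^*\coloneqq U(e_i-t')\in K_i$. Since $y_i=U(e_i-Te_i)$,
\begin{equation*}
y^*=y_i+Y\xi,\qquad\text{where }\xi\coloneqq(I-T)^{-1}(Te_i-t').
\end{equation*}
The column sums of $(I-T)^{-1}$ are at most $k$, so $\norm\xi_1\le2k$. From $\xi=Te_i-t'+T\xi$ we get $\norm\xi_\infty\le k/n+2k^2/n\le3k^2/n$. For large $n$ we have $\abs{\xi_i}\le1/2$, and therefore $\norm{y_i}\le2(L+2kL)$ and $\norm{\xi_iy_i}=O(n^{-7/10})$. Now
\begin{equation*}
y_i=(y^*-\xi_iy_i)-\sum_{j\ne i}\xi_jy_j .
\end{equation*}
The first term lies in a fixed ball of radius $R=R_i+O(n^{-7/10})$. Since $\norm\xi\le3k^2/\sqrt n$, the second lies in a centered ellipsoid determined by $(y_j)_{j\ne i}$, whose semiaxes $a_1,\dots,a_n\ge0$ satisfy $\sum_ja_j^2\le9k^4L^2$.

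For any $s>0$, a comparison of support functions shows that the sum of the ball and the ellipsoid lies in an ellipsoid with squared semiaxes $(1+s)R^2+(1+1/s)a_j^2$. Its volume is at most
\begin{equation*}
\kappa_nR^n\exp\left(\frac{ns}2+\frac{9k^4L^2}{2sR^2}\right).
\end{equation*}
Taking $s=n^{-3/10}$ and using $R_i\ge1/L$, we obtain the bound $\kappa_nR_i^n\exp(O(n^{7/10}))$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma_usc}]
Let $c$ be the limit superior, which we may assume to be positive. Along a subsequence, there are closed sets $F_i^k$ surrounding points $x^k$, with $\min_iP_i^k(F_i^k)\to c$. By tightness, a fixed ball meets all the $F_i^k$ for large $k$, and so it contains $x^k$. Passing to a further subsequence, $x^k\to x$ and $F_i^k$ converges in the Painlev\'e--Kuratowski sense to a nonempty closed set $F_i$. Each point of $F_i$ is a limit of points of $F_i^k$. Hence the $F_i$ surround $x$.

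For $s>0$, choose a compact set $K$ with $P_i^k(K)\ge1-s$ for all $i$ and $k$. For large $k$, the set $F_i^k\cap K$ lies in the closed $s$-neighborhood of $F_i$. By the portmanteau theorem, that neighborhood has $P_i$-measure at least $c-s$. Letting $s\to0$ gives $P_i(F_i)\ge c$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma_position}]
For (i), consider the continuous function $\Psi(A)=\sum_i\int\log\norm{A\hat y}\,dP_i(y)$ on matrices of determinant one. The integrals $\int\log\abs{u^\top\hat y}\,dP_i(y)$ are bounded below uniformly over unit vectors $u=(u',u_n)$. Indeed, if $\norm{u'}$ is smaller than a suitable constant, then $\abs{u^\top\hat y}\ge1/2$ on the supports. Otherwise $u^\top\hat y$ has a uniformly bounded density.

Taking for $u$ a top right singular vector of $A$, we obtain $\Psi(A)\ge n\log\norm A-O(1)$. Hence $\Psi$ has a minimizer $A$. For symmetric $H$ of trace zero, differentiation of $\Psi(e^{sH}A)$ at $s=0$ gives $\tr(H\sum_i\int yy^\top d\mu_i)=0$. So $\sum_i\int yy^\top d\mu_i$ is a multiple of $I$, and its trace is $n$.

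For (ii), let $y_i\in F_i$. By Lemma \ref{lemma_cone}, $A^{-1}U\mathbf 1=\sum_is_i\hat y_i$ with all $s_i>0$. The last coordinate of this vector is $\sum_is_i>0$. Dividing by it gives a vector $\hat x$ with $x\in\triangle[y_1,\dots,y_n]$, and $x$ depends only on $A$ and $U$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma_macbeath}]
Since $\abs{\det Z}$ is convex in each column, we may replace the $E_i$ by their closed convex hulls. Apply to all of them the Steiner symmetrization about one hyperplane through the origin, say $e_n^\perp$. If $(z_i',s_i)$ lies in the $i$-th symmetral, then both points $(z_i',b_i\pm s_i)$ lie in $E_i$, where $b_i$ is the height of the midpoint of the chord above $z_i'$. The determinant is linear in the last row. Its value at $s$ is thus half the difference of its values at $b+s$ and $b-s$, so the supremum does not increase.

A suitable sequence of such symmetrizations makes all $n$ bodies converge to centered balls of the same volumes. For these, orthogonal columns give the product of the radii.
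\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma_rounding}]
Let $q_0(x,z)=\det(\sum_i(x_iN_i+z_i\theta^2M_i))$ and define
\begin{equation*}
q_i=(\partial_{x_i}+\theta^{-1}\partial_{z_i})\,q_{i-1}\big|_{x_i=z_i=0},\qquad i=1,\dots,n .
\end{equation*}
Each $q_i$ is stable or zero, has nonnegative coefficients, and has degree at most one in every $x_j$. Let $\Gamma_i$ be the infimum of $q_i/\prod_{j>i}x_j$ over positive values $x_j=z_j$, $j>i$. Then $\Gamma_0=\Capa(N+\theta^2M)$ and $\Gamma_n=q_n=D(N+\theta M)$. It suffices to show that $\Gamma_{i-1}\le e^\theta\Gamma_i$.

Fix the variables with $j>i$ at positive values and write $q_{i-1}=a(z_i)+x_ib(z_i)$. The required inequality follows from
\begin{equation}\label{univariate}
\inf_{t>0}\frac{a(t)+tb(t)}t\le e^\theta\big(b(0)+a'(0)/\theta\big).
\end{equation}
If $a(0)=0$, this is seen by letting $t\to0$. Suppose that $a(0)>0$, and put $\alpha=a'(0)/a(0)$ and $\beta=b(0)/a(0)$. The polynomial $a$ is stable, so its zeros are real and negative, and $a(t)\le a(0)e^{\alpha t}$ for $t\ge0$. Stability of $a(z)+xb(z)$ implies that $b/a$ has nonpositive imaginary part in the upper half-plane. Hence $b/a$ is nonincreasing on $[0,\infty)$. Therefore
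\begin{equation*}
\frac{a(t)+tb(t)}t\le a(0)e^{\alpha t}(\beta+1/t).
\end{equation*}
Taking $t=\theta/\alpha$, or $t\to\infty$ if $\alpha=0$, proves \eqref{univariate}. The last assertion of the lemma is the case $N=0$, $\theta=1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma_completion}]
Fix positive numbers $x_i$ and relabel so that $x_1\ge\dots\ge x_n$. Put $c=x_m$, $\eta=\theta^2h$ and
\begin{equation*}
A=\sum_ix_iM_i,\qquad A'=\sum_ix_i(M_i+S_i),\qquad B=\sum_{i\le n-m}\min(x_i,c)N_i .
\end{equation*}
Write $\alpha_j=\lambda_j(A)$ and $\beta_j=\lambda_j(B)$. By (i), all $\alpha_j$ are positive. We have $\lambda_j(A')\ge\alpha_j$ for all $j$ and, by (ii), $\lambda_j(A')\ge ch$ for $j\le n-m$. Proposition \ref{proposition_known} (iii), applied to $B+\theta^2A'$, gives
\begin{equation}\label{three_products}
\det\Big(\sum_ix_iN_i+\theta^2A'\Big)\ge\theta^{4m}\prod_{j\le m}\alpha_j\prod_{m<j\le n-m}(\beta_j+\eta c)\prod_{j>n-m}\alpha_j .
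\end{equation}
We bound the three products in turn.

For the first, (i) shows that, for every $t>0$,
\begin{equation*}
\prod_j(1+t\alpha_j)=\det(I+tA)\ge\det\Big(\sum_i(1+tx_i)M_i\Big)\ge\frac12\,t^m\prod_{i\le m}x_i .
\end{equation*}
The coefficients of the polynomial on the left are positive and log-concave. So for some $t$ the term of degree $m$ is the largest of its $n+1$ terms. Its coefficient is at most $\binom nm\prod_{j\le m}\alpha_j$, and $\binom nm\le(en/m)^m$. Hence
\begin{equation}\label{top}
\prod_{j\le m}\alpha_j\ge\frac1{2(n+1)}\Big(\frac m{en}\Big)^m\prod_{i\le m}x_i .
\end{equation}

For the second, let $Y_0$ consist of the first $n-m$ columns of $Y$, and let $X$ be the diagonal matrix with entries $\min(x_i,c)$, $i\le n-m$. Since $X\preceq cI$,
\begin{equation*}
\prod_{j\le n-m}(\beta_j+\eta c)=\det(X^{1/2}Y_0^\top Y_0X^{1/2}+\eta cI)\ge\det X\,\det(Y_0^\top Y_0+\eta I).
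\end{equation*}
Here $\det X=c^m\prod_{m<i\le n-m}x_i$. The inequalities of Fischer and Hadamard give $\det(Y^\top Y+\eta I)\le2^m\det(Y_0^\top Y_0+\eta I)$. Also, $\tr B\le cn$ implies $\prod_{j\le m}(\beta_j+\eta c)\le(2cn/m)^m$. Thus
\begin{equation}\label{middle}
\prod_{m<j\le n-m}(\beta_j+\eta c)\ge\Big(\frac m{4n}\Big)^m\det(Y^\top Y+\eta I)\prod_{m<i\le n-m}x_i .
\end{equation}

For the third, let $A_0=\sum_i\min(x_i,x_{n-m})M_i\preceq A$. By (i), all eigenvalues of $A_0$ are at most $x_{n-m}$, and $\det A_0\ge\frac12x_{n-m}^{\,n-m}\prod_{i>n-m}x_i$. Therefore
\begin{equation}\label{bottom}
\prod_{j>n-m}\alpha_j\ge\prod_{j>n-m}\lambda_j(A_0)\ge\frac12\prod_{i>n-m}x_i .
\end{equation}
Substituting \eqref{top}, \eqref{middle} and \eqref{bottom} in \eqref{three_products} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem_balls}]
Let $\rho_*=e^{-4/\epsilon}$ and choose $h_0\in(0,1/9)$ so small that
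\begin{equation}\label{choice}
(3\sqrt{h_0})^\epsilon\cdot2\sqrt2/\rho_*\le1/2 .
\end{equation}
Set $h=\epsilon h_0/2$, $\eta=\epsilon^2h$ and $r=\epsilon\sqrt\eta$, so that $r\le\sqrt{h_0}<1$. These numbers depend only on $\epsilon$. Throughout, $n$ is large in terms of $\epsilon$. We put $m=\lceil\epsilon n\rceil\le2\epsilon n$ and $\zeta=n^{-5}$.

\emph{Step 1: balls of sufficient mass.} The function
\begin{equation*}
g_i(z)\coloneqq\mu_i(\Ball_r(z))/(\kappa_nr^n)
\end{equation*}
is a probability density, supported in $\Ball_2(0)$ and bounded by $1/(\kappa_nr^n)$. The set where $g_i<a_0\coloneqq\zeta/(2^n\kappa_n)$ has $g_i$-mass at most $\zeta$. The remaining values of $g_i$ lie in $O(n)$ intervals $[2^la_0,2^{l+1}a_0)$, $l\ge0$. Let $[a_i,2a_i)$ be the lowest of them whose preimage $E_i$ has $g_i$-mass at least $\zeta$. It exists because the total mass is one. The set $H_i\coloneqq\{g_i\ge a_i\}$ contains $E_i$ and has $g_i$-mass at least $1-\ell$, where $\ell=O(n^{-4})$ does not depend on $i$.

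Define $\rho_i$ by $\kappa_n\rho_i^n=\zeta/(2a_i)$. Then $\vol(E_i)\ge\kappa_n\rho_i^n$. Since $a_0\le a_i\le1/(\kappa_nr^n)$, we have $r/2\le\rho_i\le2$. Every $z_i\in H_i$ satisfies \eqref{ball_mass}. It remains to find points $z_i\in H_i$ for which \eqref{ball_determinant} holds.

\emph{Step 2: capacity.} For $z\in H_i$, let $\mu_{i,z}$ be $\mu_i$ conditioned on $\Ball_r(z)$, and let
\begin{equation*}
Q_i(z)=\int yy^\top d\mu_{i,z}(y),\qquad M_i=\int_{H_i}Q_i(z)g_i(z)\,dz,\qquad G=\sum_iM_i .
\end{equation*}
By Fubini's theorem, $M_i\preceq\int yy^\top d\mu_i$, and $\tr M_i\ge1-\ell$. Thus $G\preceq I$ and $\det G\ge1-n\ell$. The polynomial $p(x)=\det(\sum_ix_iM_i)/\det G$ satisfies $\partial_ip(\mathbf 1)=\tr(G^{-1}M_i)\ge1-\ell$, and these derivatives sum to $n$. Hence $\frac12\norm{\nabla p(\mathbf 1)-\mathbf 1}_1\le n\ell$. By Proposition \ref{proposition_known} (ii),
\begin{equation}\label{capacity_half}
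\Capa(M)\ge(1-n\ell)^{n+1}\ge1/2 .
\end{equation}

Let $\Delta$ be the supremum of $D(Q_1(z_1),\dots,Q_n(z_n))$ over $z_i\in H_i$. We fix centers $z_i\in H_i$ at which this mixed discriminant is at least $\Delta/2$. For the corresponding random matrix $Y$, \eqref{second_moment} gives
\begin{equation}\label{half_delta}
E(\det Y)^2\ge\Delta/2 .
\end{equation}
By multilinearity and Lemma \ref{lemma_rounding}, $\Delta\ge D(M)\ge e^{-n}/2$. As $\abs{\det Y}\le1$, it follows that $E\abs{\det Y}\ge e^{-n}/4$. This proves \eqref{ball_determinant} when $\prod_i\rho_i\le e^{-n}$. From now on we assume that $\prod_i\rho_i>e^{-n}$.

\emph{Step 3: spread of the measures.} Let $S_i$ be the average of $Q_i(z)$ with $z$ uniform on $E_i$. We verify condition (ii) of Lemma \ref{lemma_completion}. The nonnegative numbers $\log(2/\rho_i)$ have sum less than $2n$, so fewer than $\epsilon n/2$ indices have $\rho_i<\rho_*$. Any set $J$ of $m$ indices therefore has a subset $J'$ of at least $\epsilon n/2$ indices with $\rho_i\ge\rho_*$.

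Draw $i$ uniformly from $J'$, then $z$ uniformly from $E_i$, and then $y$ from $\mu_{i,z}$. The density of $z$ is at most $1/(\kappa_n\rho_*^n)$. Moreover, $\norm{y-z}\le r$ and $\bar S\coloneqq Eyy^\top=\abs{J'}^{-1}\sum_{i\in J'}S_i$.

Suppose that $\lambda_{n-m}(\bar S)<h_0/n$. Let $\Pi$ be the orthogonal projection onto the span of eigenvectors for the $m$ smallest eigenvalues of $\bar S$. Then $E\norm{\Pi y}^2\le h_0$. By Markov's inequality, $\norm{\Pi z}\le2\sqrt{h_0}+r\le3\sqrt{h_0}$ with probability at least $3/4$. On the other hand, $\norm z\le2$, and $\kappa_m\kappa_{n-m}\le2^{n/2}\kappa_n$ because a product of two unit balls lies in a ball of radius $\sqrt2$. By \eqref{choice}, the same probability is at most
\begin{equation*}
\frac{\kappa_m(3\sqrt{h_0})^m\,\kappa_{n-m}2^{n-m}}{\kappa_n\rho_*^n}\le2^{-n},
\end{equation*}
a contradiction. Hence $\lambda_{n-m}(\sum_{i\in J}S_i)\ge\abs{J'}h_0/n\ge h$.

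\emph{Step 4: the determinant.} For an $n\times n$ matrix $X$, let $\Phi(X)=\det(X^\top X+\eta I)$. The gradient of $\log\Phi$ is $2X(X^\top X+\eta I)^{-1}$, which has operator norm at most $\eta^{-1/2}$. Consequently,
\begin{equation}\label{lipschitz}
\text{moving each column by at most $r$ changes $\log\Phi$ by at most $\epsilon n$.}
\end{equation}
Let $\Phi^*$ be the supremum of $\Phi$ over matrices whose $i$-th column lies in $H_i$ for every $i$. It is finite, and Lemma \ref{lemma_macbeath} gives $\Phi^*\ge\prod_i\rho_i^2$.

Choose $z_i'\in H_i$ with $\Phi(Z')\ge\Phi^*/2$. Let $\bar y_i$ be the mean of $\mu_{i,z_i'}$ and put $N_i=\bar y_i\bar y_i^\top$. Then $\norm{\bar y_i}\le1$, $N_i\preceq Q_i(z_i')$ and, by \eqref{lipschitz}, $\Phi(\bar Y)\ge e^{-\epsilon n}\Phi^*/2$. The matrix $N_i+\epsilon(M_i+S_i)$ is dominated by the integral of $Q_i$ against a measure on $H_i$ of total mass at most $1+2\epsilon$. By \eqref{capacity_half} and Step 3, we may apply Lemmas \ref{lemma_rounding} and \ref{lemma_completion} with $\theta=\epsilon$. They yield
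\begin{align*}
(1+2\epsilon)^n\Delta&\ge D\big(N+\epsilon(M+S)\big)\ge e^{-\epsilon n}\Capa\big(N+\epsilon^2(M+S)\big)\\
&\ge\frac{e^{-2\epsilon n}}{8(n+1)}\left(\frac{\epsilon^6}{4e}\right)^{2\epsilon n}\Phi^* .
\end{align*}
Thus $\Delta\ge e^{-C'n\epsilon\log(1/\epsilon)}\Phi^*$ for an absolute constant $C'$.

Finally, the random matrix in \eqref{half_delta} satisfies $(\det Y)^2\le\Phi(Y)\le e^{\eps}\Phi^*$, again by \eqref{lipschitz}, where the exponent is $\eps\coloneqq\epsilon n$. Therefore
\begin{equation*}
E\abs{\det Y}\ge\frac{E(\det Y)^2}{(e^{\epsilon n}\Phi^*)^{1/2}}\ge\frac12\,e^{-C'n\epsilon\log(1/\epsilon)-\epsilon n/2}\prod_i\rho_i ,
\end{equation*}
which implies \eqref{ball_determinant}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem_lower}]
By Lemma \ref{lemma_usc}, we may assume that the $P_i$ have bounded densities with compact support. Let $\varphi$ and $\mu_i$ be as in Lemma \ref{lemma_position}.

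For (i), apply Theorem \ref{theorem_window} with $\nu_i=\mu_i$ and $\Theta=\{t\ge0:\sum_jt_j\le1/2\}$, so that $v=2^{-n}/n!$. The columns of $Y$ are unit vectors. Hence, by \eqref{second_moment} and Proposition \ref{proposition_known} (i), $a\ge E(\det Y)^2\ge n!/n^n$.

In the situation of \eqref{volume_condition}, every $W_j(U)$ contains a unit vector. So $U=Y^*(I-T^*)^{-1}$ for some $T^*\in\Theta^n$ and some matrix $Y^*$ with unit columns. It follows that $\norm{u_j}\le2$ for all $j$, and that $\norm{y_i}=\norm{u_i-UTe_i}\le3$. We may thus take $V_i=3^n\kappa_n$. Since $\kappa_n\le(2\pi e/n)^{n/2}$ and $2n\le2^n$, some frame satisfies
\begin{equation*}
\mu_i(W_i(U))\ge\frac{(6\sqrt{2\pi en})^{-n}}{2n}\ge(50\sqrt n)^{-n}\qquad\text{for all }i .
\end{equation*}
Now (i) follows from Lemma \ref{lemma_position} (ii) with $w_i=1$.

For (ii), fix $\epsilon\in(0,1/4)$ and take $r$, $z_i$ and $\rho_i$ from Theorem \ref{theorem_balls}. Let $\nu_i$ be the distribution of $y/\rho_i$, where $y$ follows $\mu_i$ conditioned on $\Ball_r(z_i)$. The hypotheses of Theorem \ref{theorem_extreme} hold with $R_i=r/\rho_i$ and $L=2/r$. By \eqref{ball_determinant}, $a\ge e^{-Cn\epsilon\log(1/\epsilon)}$. Let $U$ be the resulting frame and let $F_i=\{y:\varphi(y)/\rho_i\in W_i(U)\}$. By \eqref{ball_mass},
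\begin{equation*}
P_i(F_i)\ge\mu_i(\Ball_r(z_i))\,\nu_i(W_i(U))\ge\frac{R_i^n}{2n^5}\cdot\frac{e^{-o(n)-Cn\epsilon\log(1/\epsilon)}}{n!\,\kappa_nR_i^n},
\end{equation*}
where the term $o(n)$ does not depend on the $P_i$. These sets surround a point, by Lemma \ref{lemma_position} (ii). In view of Remark \ref{remark_stirling},
\begin{equation*}
\liminf_{d\to\infty}d\,c_d^{2/d}\ge\frac e{2\pi}\,e^{-2C\epsilon\log(1/\epsilon)} .
\end{equation*}
Letting $\epsilon\to0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma_corner}]
Take $x=0$. By separation, the sets surround $0$ exactly when no linear functional takes a positive value on each of them. This property passes to the convex hulls of the $F_i$, and hence to their interiors $O_i$, which are nonempty.

Any $d$ vectors $y_i\in O_i$, $i\ne j$, are linearly independent. Otherwise some functional $\ell\ne0$ vanishes on all of them. After a change of sign, $\ell$ is nonnegative at some point of $O_j$, and by openness it takes a positive value on every $O_i$, which is impossible. Since the $O_i$ are convex, it follows that $0$ is not in the convex hull of $\bigcup_{i\ne j}O_i$. This hull is open, so some functional $\ell_j$ is positive on it.

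Choose $y_i\in O_i$ for all $i$. There is a relation $\sum_ib_iy_i=0$ with nonnegative coefficients, not all zero, and by the independence just proved all $b_i$ are positive. The matrix $(b_i\ell_j(y_i))_{j,i}$ has zero row sums and positive off-diagonal entries. By the Perron--Frobenius theorem, its left kernel is spanned by a positive vector. Every linear relation among $\ell_1,\dots,\ell_n$ lies in this kernel, and a nontrivial relation exists because $n>d$. After positive rescaling, $\sum_j\ell_j=0$ is therefore the only relation, up to a multiple.

Hence $y\mapsto(\ell_j(y))_j$ is an isomorphism of $\R^d$ onto $\mathbf 1^\perp$. Let $v_j$ be the preimage of $e_j-\mathbf 1/n$. For $y\in O_i$, we have $y=\sum_{j\ne i}\ell_j(y)(v_j-v_i)\in C_i$. Taking closures gives $F_i\subset C_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem_upper}]
Let $V$ be $d!$ times the volume of the simplex, so that $V=\abs{\det(v_j-v_i)_{j\ne i}}$ for every $i$. Let $\xi_i$ have distribution $\gamma$ conditioned on $x+C_i$. Its mean is
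\begin{equation*}
m_i=x+\sum_{j\ne i}t_{ij}(v_j-v_i)\qquad\text{with all }t_{ij}>0 .
\end{equation*}
Among nonnegative variables with a given mean, the exponential has the largest differential entropy. By subadditivity, the entropy of $\xi_i$ is thus at most $\log V+\sum_{j\ne i}\log(et_{ij})$. On the other hand, this entropy equals $\log\gamma(x+C_i)+\frac d2\log(2\pi)+\frac12E\norm{\xi_i}^2$. Put $s=n^{-1}\sum_i\norm{m_i}^2$. Averaging over $i$, we obtain
\begin{equation}\label{entropy}
\frac1n\sum_i\log\gamma(x+C_i)\le\log\Big(V\prod_{i\ne j}t_{ij}^{1/n}\Big)+d-\frac d2\log(2\pi)-\frac s2 ,
\end{equation}
where the product is over ordered pairs.

Let $V'$ be $d!$ times the volume of $\triangle[m_1,\dots,m_n]$, and let $\mathcal L$ be the Laplacian of the directed complete graph with weights $t_{ij}$. Each coordinate of $(m_i-x)_i$ is obtained by applying $-\mathcal L$ to the corresponding coordinate of $(v_i)_i$. So $V'/V$ is the absolute determinant of the map induced by $\mathcal L$ on $\R^n/\R\mathbf 1$. This determinant is the sum of the principal minors of $\mathcal L$ of order $d$. By the matrix-tree theorem, it is the sum, over the $n^d$ rooted spanning trees, of the products of their edge weights. Each directed edge lies in a fraction $1/n$ of these trees. The inequality between arithmetic and geometric means therefore gives
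\begin{equation*}
V'\ge Vn^d\prod_{i\ne j}t_{ij}^{1/n}.
\end{equation*}
With $\bar m=n^{-1}\sum_im_i$, the same inequality applied to eigenvalues gives
\begin{equation*}
V'^2=n\det\Big(\sum_i(m_i-\bar m)(m_i-\bar m)^\top\Big)\le n\,(ns/d)^d .
\end{equation*}
Hence the right-hand side of \eqref{entropy} is at most
\begin{equation*}
\frac12\log n+\frac d2\log\frac s{2\pi nd}+d-\frac s2 .
\end{equation*}
This is largest at $s=d$, where it equals $\frac12\log n+\frac d2\log\frac e{2\pi n}$.
\end{proof}

\end{document}
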